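\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Singular limits of gradient reaction diffusion systems and global in time front propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sharp interface limit of a reaction diffusion system whose potential depends on the space variable and has two wells of different depth. No comparison principle is assumed. For initial data shaped on the fastest traveling wave, we prove that the limit interface is, for all times, the front given by the viscosity solution of the eikonal equation. The solutions converge to the wells locally uniformly away from the front and from the negligible set where it collides with itself.
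\end{abstract}

\section{Introduction}

If a material has two stable states, the one of lower energy invades the other through a thin moving layer. In alloys, liquid crystals and superconductors the state is described by several order parameters, and the simplest model of the invasion is the gradient system
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
u^\eps_t-\eps\Delta u^\eps+\eps^{-1}W_u(x,u^\eps)=0&\mbox{in }\R^n\times(0,+\infty),\\
u^\eps(x,0)=g^\eps(x)&\mbox{in }\R^n.
\end{array}\right.
\end{equation}
Here $u^\eps$ takes values in $\R^m$, and $W(x,\cdot)$ has a local minimum at $0$ and its global minimum at $b$. Our purpose is to find the limit of $u^\eps$ as $\eps\to0$ on the whole time axis.

For $m=1$ the answer is classical, see G\"artner \cite{ga}, Barles-Bronsard-Souganidis \cite{bbs} and Barles-Soner-Souganidis \cite{bss}. Let $c(x)$ be the velocity of the traveling wave joining the wells, and let $d$ be the signed distance from the boundary of the region $\Omega$ initially occupied by $b$, negative in $\Omega$. Then $u^\eps\to b$ in $\{v<0\}$ and $u^\eps\to0$ in $\{v>0\}$, where $v$ is the viscosity solution of
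\begin{equation}\label{hj}
v_t+c(x)|Dv|=0\quad\mbox{in }\R^n\times(0,+\infty),\qquad v(x,0)=d(x).
\end{equation}
This holds for all times, even though the front develops corners and changes topology. The proofs rest on the maximum principle. So does the general method of Barles-Souganidis \cite{bs}, which reduces such global statements to local comparisons with smooth evolutions.

For $m\geq2$ the system does not preserve any order in general, and to our knowledge the corresponding global result has remained open, even when $W$ is independent of $x$. The obstacle is the following. When two portions of the layer collide, the solution leaves the neighborhood of the traveling wave and we have no description of what it does next. The outcome is a disturbance of size one, about which the linear stability of the wave says nothing. It could in principle spread along the rest of the front and change its velocity.

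We prove that this does not happen if the wave is the fastest one and is nondegenerate. Theorem \ref{main} states that, for well prepared data, the asymptotics of (\ref{sys}) is governed by (\ref{hj}) globally in time. The dimensions $n,m$ and the smooth bounded set $\Omega$ are arbitrary, the velocity depends on $x$, and $W$ may have any number of further critical points. At every regular point of the front, before or after the onset of singularities, we also obtain the profile of $u^\eps$ with an error $O(\eps)$.

From \cite{bs} we keep the idea of testing the solution against a smooth evolution defined only locally. In place of the comparison principle we prove a locality principle: near the front, and along a ray which has not yet reached the cut locus, $u^\eps$ is exponentially close to a solution with a smooth layer, whatever happens on the other rays. The proof is a relative energy estimate, localized as in the weak-strong uniqueness argument of Dafermos \cite{da}. It works for large disturbances because the fastest wave is a global minimizer of an exponentially weighted energy.

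That energy goes back to Fife-McLeod \cite{fml}. It was developed for systems by Muratov \cite{mu} and Lucia-Muratov-Novaga \cite{lmn}, who constructed the fastest wave and showed that its velocity bounds propagation in cylinders, and by Risler \cite{r1}, who proved convergence to traveling waves on the line. In higher dimension Risler treated radial solutions \cite{r2} and solutions without invasion \cite{r3}. Small perturbations of planar fronts of systems are studied by Kapitula \cite{ka} and de Rijk-van Winden \cite{rw}, and our construction of the smooth layer uses the splitting into a phase and a damped remainder that is standard in that theory. Global geometric limits of other special systems were obtained by comparison arguments in Barles-Evans-Souganidis \cite{bes} and Soravia-Souganidis \cite{ss}. For wells of equal depth the limit is a curvature flow. On that different problem we mention the result of Fischer-Marveggio \cite{fm} for smooth flows and the global one of Laux-Takasao \cite{lt}, both for particular systems.

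Throughout the paper $B(x,\rho)$ is an open ball, $D$ is the gradient in $x$, constants $C$ do not depend on $\eps$, and $o(1)$ refers to $\eps\to0$. We often write $u$ for $u^\eps$.

\section{Definitions and preliminary facts}\label{prel}

Let $c\in C^\infty(\R^n)$ have bounded derivatives and satisfy $0<c_0\leq c\leq c_1$. Let $\Omega$ be a bounded open set with smooth boundary. We denote by $S$ the signed distance from $\partial\Omega$ in the Riemannian metric $c^{-2}|dx|^2$, negative in $\Omega$. By the control representation formula, the solution $v(x,t)$ of (\ref{hj}) is the minimum of $d$ on the closed ball of center $x$ and radius $t$ for this metric. Therefore
$$\{v<0\}=\{S(x)<t\},\qquad\{v>0\}=\{S(x)>t\}.$$

A \emph{ray} is a unit speed geodesic which leaves $\partial\Omega$ along the outer normal. Its cut time is the supremum of the times $r$ at which $S=r$ on the ray, and the \emph{cut locus} $\Sigma$ is the set of points reached at finite cut times. We use the following known facts, see \cite{it,mm}. The cut time is a continuous function from $\partial\Omega$ to $(0,+\infty]$. The set $\Sigma$ is closed and has measure zero. For small $r_1>0$, the normal exponential map, restricted to times between $-r_1$ and the cut time, is a diffeomorphism onto $\{S>-r_1\}\setminus\Sigma$.

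Thus if $x_0\notin\Sigma$ and $r_0=S(x_0)\geq0$, there are $\rho>0$ and coordinates $x=X(r,y)$ on
$$\mathcal O=(-3\rho,r_0+3\rho)\times\{y\in\R^{n-1}:|y|<4\rho\}$$
such that $X(r_0,0)=x_0$, $S(X(r,y))=r$, and the curves $X(\cdot,y)$ are rays. Since rays are orthogonal to the level sets of $S$,
\begin{equation}\label{lap}
|DS|=c^{-1},\qquad DS\cdot Dy_i=0,\qquad
\Delta=c^{-2}\partial_r^2+\gamma^0\partial_r+\gamma^{ij}\partial_{y_i}\partial_{y_j}+\gamma^i\partial_{y_i},
\end{equation}
with smooth coefficients, $\gamma^0=\Delta S$ and $(\gamma^{ij})$ positive definite.

We will also need to apply integral inequalities to functions that do not vanish at the ends of an interval.

\begin{lem}\label{cut}
Let $F(s,z,z')$ satisfy $|F|\leq C(|z|^2+|z'|^2)$ for $|z|\leq R$, and suppose that $\int e^{ks}F\,ds\geq0$ for all $z\in C^1_c(\R;\R^m)$. Let $z\in C^1([s_1,s_2];\R^m)$ with $|z|\leq R$, and let $1\leq L\leq(s_2-s_1)/2$. If $F(s,z,z')\geq0$ on $[s_1,s_1+L]$ and on $[s_2-L,s_2]$, then
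$$\int_{s_1}^{s_2}e^{ks}F\,ds\geq-\frac{C'}L\int_{s_1}^{s_2}e^{ks}(|z|^2+|z'|^2)\,ds,$$
where $C'$ depends only on $C$.
\end{lem}
\begin{proof}
Each end interval contains a unit interval which carries at most the fraction $2/L$ of the integral on the right. Multiply $z$ by a cut-off function which equals one between these two unit intervals and drops to zero across them, and apply the hypothesis to the product. On the unit intervals we use the bound on $|F|$, and beyond them $F\geq0$.
\end{proof}

\section{Asymptotics of reaction diffusion systems}

We begin with the assumptions. The potential $W$ is smooth, and each of its derivatives is bounded on $\R^n\times\{|u|\leq R\}$ for every $R$. There are $b\in\R^m\setminus\{0\}$ and $\lambda,R_0>0$ such that, for all $x$,
\begin{equation}\label{W}
\left\{\begin{array}{l}
W_u(x,a)=0\mbox{ and }W_{uu}(x,a)\geq\lambda I\quad\mbox{for }a\in\{0,b\},\\
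W(x,0)=0,\qquad W(x,u)>W(x,b)\quad\mbox{for }u\neq b,\\
u\cdot W_u(x,u)\geq0\quad\mbox{for }|u|\geq R_0.
\end{array}\right.
\end{equation}
As in the scalar theory, we are given a smooth family of traveling waves $q(s,x)$, with velocity $c(x)$ as in Section \ref{prel}:
\begin{equation}\label{tw}
\left\{\begin{array}{l}
q_{ss}+c(x)q_s=W_u(x,q),\\
|\partial q|\leq Ce^{-(c(x)+\mu)s}\ \mbox{ for }s\geq0,\qquad|\partial(q-b)|\leq Ce^{\mu s}\ \mbox{ for }s\leq0.
\end{array}\right.
\end{equation}
Here $\partial$ is any derivative in $(s,x)$, of order zero or higher, and $C,\mu>0$ are locally uniform in $x$. These decay rates are the ones dictated by the linearization at the wells. We require the wave to be the \emph{fastest} one, in the sense that
\begin{equation}\label{fast}
\int e^{c(x)s}\Big(\frac12|z'|^2+W(x,z)\Big)ds\geq0\quad\mbox{for all }z\in C^1_c(\R;\R^m),\ x\in\R^n,
\end{equation}
and to be \emph{nondegenerate}: for all $x$,
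\begin{equation}\label{nd}
\mbox{the kernel of }-\partial_s^2-c\,\partial_s+W_{uu}(x,q)\mbox{ in }L^2(e^{cs}ds)\mbox{ is spanned by }q_s.
\end{equation}
Finally the initial data are well prepared: for $0\leq j\leq3$,
\begin{equation}\label{data}
\left\{\begin{array}{l}
\eps^j|D^jg^\eps|\leq C\quad\mbox{in }\R^n,\\
g^\eps\to b\mbox{ in }\Omega\mbox{ and }g^\eps\to0\mbox{ in }\R^n\setminus\overline\Omega,\mbox{ locally uniformly},\\
\eps^j\big|D^j\big(g^\eps-q(d/\eps,x)\big)\big|\leq C\eps\quad\mbox{in a fixed neighborhood of }\partial\Omega.
\end{array}\right.
\end{equation}

\begin{rem}
For a fixed $x$, waves satisfying (\ref{fast}) are the variational waves of \cite{lmn}, and (\ref{nd}) follows from the transversality that Joly-Risler \cite{jr} prove for generic potentials.

Here is an explicit class of examples. Let $V$ be a Morse function on $\R^m$, equal to $|u|^2$ plus a constant for large $|u|$, with a local minimum $V(0)=0$. Suppose that $V$ has a single highest critical point $b$, of index one, joined to $0$ by a solution of $q'=-V_u(q)$. Set
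$$W(x,u)=\tfrac12|V_u(u)|^2-c(x)V(u).$$
If $c_1$ is small, then (\ref{W}) and (\ref{tw}) hold. The integral in (\ref{fast}) equals $\frac12\int e^{cs}|z'+V_u(z)|^2ds$, so it is nonnegative. An element of the kernel in (\ref{nd}) solves $z'=-V_{uu}(q)z$, and unless it is a multiple of $q'$ it grows too fast at $-\infty$. In general the orbit $q$ is curved and the mixed derivatives of $W$ change sign.
\end{rem}

Let us collect some consequences of the assumptions. The maximum principle for $|u|^2$ shows that $u^\eps$ is bounded uniformly in $\eps$. By the Schauder estimates it is then bounded in the parabolic space $C^{2+\alpha}$ with respect to the variables $(x/\eps,t/\eps)$, where $\alpha\in(0,1)$ is fixed. Choose $\theta\in(0,\frac12)$ such that $W_{uu}\geq\frac\lambda2I$ within distance $2\theta$ of the wells. Where two solutions $u,w$ are within $2\theta$ of the same well, their difference $Z$ satisfies
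\begin{equation}\label{kato}
\eps|Z|_t-\eps^2\Delta|Z|+\tfrac\lambda2|Z|\leq0\quad\mbox{on }\{Z\neq0\}.
\end{equation}
The relative potential is
$$\mathcal R(x,w,z)=W(x,w+z)-W(x,w)-W_u(x,w)\cdot z.$$
For bounded $w,z$ we have $|\mathcal R|+|\mathcal R_x|+|\mathcal R_w|\leq C|z|^2$ and $|\mathcal R_z|\leq C|z|$. For $x,z$ in bounded sets there is moreover $\kappa_0>0$ such that
\begin{equation}\label{pos}
\mathcal R(x,w,z)\geq\kappa_0|z|^2\quad\mbox{if }|w-b|\leq\kappa_0,\mbox{ or if }|w|,|w+z|\leq2\theta.
\end{equation}
In the first case $z$ need not be small, because $b$ is the only global minimum.

\begin{lem}\label{oned}
Fix $x$ and write $c=c(x)$. For every $z\in C^1_c(\R;\R^m)$ the following hold.
\begin{description}
\item[(i)] If $k>c$ and $\kappa\leq\frac14(1-c^2/k^2)\min\{1,k^2/4\}$, then
$$\int e^{ks}\Big(\frac12|z'|^2+W(x,z)\Big)ds\geq\kappa\int e^{ks}(|z'|^2+|z|^2)\,ds.$$
\item[(ii)] For all $s_0\in\R$, $\ \int e^{cs}\big(\frac12|z'|^2+\mathcal R(x,q(s+s_0,x),z)\big)ds\geq0$.
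\end{description}
Moreover the operator in (\ref{nd}) is self-adjoint, and it is bounded below by a positive constant on the orthogonal complement of $q_s$.
\end{lem}
\begin{proof}
Applying (\ref{fast}) to $z(cs/k)$, we see that the left hand side in (i) is at least $\frac12(1-c^2/k^2)\int e^{ks}|z'|^2$. We conclude by the inequality $\int e^{ks}|z'|^2\geq\frac{k^2}4\int e^{ks}|z|^2$.

The wave equation gives
$$\big(e^{cs}(\tfrac12|q_s|^2-W)\big)_s=-ce^{cs}(\tfrac12|q_s|^2+W).$$
Hence the functional in (\ref{fast}) vanishes at every translate of $q$, as does its first variation. By truncation (\ref{fast}) holds for $q(\cdot+s_0)+z$, and this is (ii).

By (ii) the operator is nonnegative. Conjugation with $e^{cs/2}$ turns it into $-\partial_s^2+c^2/4+W_{uu}(x,q)$, whose essential spectrum lies in $[\lambda,+\infty)$. The last claim now follows from (\ref{nd}).
\end{proof}

\subsection{The energy method}

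All our comparisons between two solutions have the following form. We take a smooth cut-off function $0\leq\chi\leq1$, independent of $\eps$, with compact support in $\R^n\times[0,t_1]$. We take a uniformly bounded solution $w$ of the system in a neighborhood of that support, and a function $\varphi(x,t)$ bounded in $C^{1,1}$ there. We set
$$Z=u-w,\qquad z=\chi Z,\qquad\omega=e^{\varphi/\eps},\qquad H=\varphi_t+|D\varphi|^2,$$
and we suppose that $z(\cdot,0)=0$. Then
\begin{equation}\label{eqz}
\eps z_t-\eps^2\Delta z+\mathcal R_z(x,w,z)=f,\qquad|f|\leq C(|Z|+\eps|DZ|),
\end{equation}
and $f$ is supported in the closure of $\{0<\chi<1\}$. With $\mathsf e=\frac12\eps^2|Dz|^2+\mathcal R(x,w,z)$, define
$$E(t)=\int\omega\,\mathsf e\,dx,\qquad I(t)=\int\omega|z|^2dx,\qquad N(t)=\int\omega(\eps^2|Dz|^2+|z|^2)\,dx.$$

\begin{lem}\label{energy}
Let $0<\eta\leq1$ and $\eps\leq\eta^2$. Suppose that on a time interval $[0,t_*]\subset[0,t_1]$
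\begin{description}
\item[(a)] $\eta N\leq C_0(E+\eta I)$;
\item[(b)] $\int\omega H(\mathsf e+\eta|z|^2)\,dx\leq\eta^2N$;
\item[(c)] $\eps|w_t+D\varphi\cdot Dw|\leq\eta^2$ on the support of $\chi$.
\end{description}
Then there is $C_1$, independent of $\eta$, $\eps$ and $t_*$, such that
$$\sup_{[0,t_*]}N\leq\frac{C_0t_1}{\eps\eta}\,e^{C_1\eta t_1/\eps}\sup_{[0,t_*]}\int\omega|f|^2dx.$$
\end{lem}
\begin{proof}
Let $\mathcal D=\eps(\partial_t+D\varphi\cdot D)$. For any compactly supported $F$,
$$\eps\frac d{dt}\int\omega F=\int\omega\big((H+\eps\Delta\varphi)F+\mathcal DF\big).$$
We compute
$$\mathcal D\mathsf e=\eps^2Dz:D(\mathcal Dz)+\mathcal R_z\cdot\mathcal Dz-\eps^3D^2\varphi(Dz,Dz)+\mathcal R_w\cdot\mathcal Dw+\eps D\varphi\cdot\mathcal R_x.$$
An integration by parts and (\ref{eqz}) show that the first two terms contribute
$$\int\omega\,\mathcal Dz\cdot(-\eps^2\Delta z-\eps D\varphi\cdot Dz+\mathcal R_z)=\int\omega\,\mathcal Dz\cdot(f-\mathcal Dz).$$
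By (c) the other three, and the term with $\Delta\varphi$, contribute at most $C\eta^2N$. Using (b) and then (a),
\begin{align*}
\eps(E+\eta I)'&\leq\int\omega\,\mathcal Dz\cdot(f+2\eta z-\mathcal Dz)+C\eta^2N\\
&\leq\int\omega|f|^2+C\eta^2N\leq\int\omega|f|^2+C_1\eta(E+\eta I).
\end{align*}
The statement follows from Gronwall's lemma and (a).
\end{proof}

The growth rate $C_1\eta$ can be made as small as we wish, and this is what we will exploit. We will turn integral bounds into pointwise ones by means of $\eps|DZ|\leq C$: if the $L^2$ norm of $Z$ on $B(x,\eps)$ is exponentially small in $1/\eps$, then so is $|Z(x)|$.

\subsection{The singular limit}

\begin{thm}\label{main}
Assume (\ref{W}), (\ref{tw}), (\ref{fast}), (\ref{nd}), (\ref{data}). Let $u^\eps$ solve (\ref{sys}) and let $v$ be the viscosity solution of (\ref{hj}). Then, as $\eps\to0$,
$$u^\eps(x,t)\longrightarrow\left\{\begin{array}{ll}
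0&\mbox{in }\{(x,t):t\geq0,\ v(x,t)>0\},\\
b&\mbox{in }\{(x,t):t\geq0,\ v(x,t)<0,\ x\notin\Sigma\},
\end{array}\right.$$
locally uniformly. In particular $u^\eps(\cdot,t)\to b\,\mathbf 1_{\{v(\cdot,t)<0\}}$ in $L^1_{\rm loc}(\R^n)$ for every $t\geq0$.

Moreover, if $x_0\notin\Sigma$ and $S(x_0)\geq0$, there is a smooth function $\sigma$, independent of $\eps$, such that
\begin{equation}\label{profile}
u^\eps(x,t)=q\Big(c(x)\Big(\frac{S(x)-t}\eps+\sigma\Big),x\Big)+O(\eps)
\end{equation}
uniformly in a fixed neighborhood of $(x_0,S(x_0))$ in $\R^n\times[0,+\infty)$.
\end{thm}

\begin{rem}
The shift $\sigma$ is given by (\ref{sigma}) below. If $W$ does not depend on $x$, it says that the layer moves with normal velocity $c-\eps\mathcal K$ to first order, where $\mathcal K$ is the sum of the principal curvatures of the front. We make no claim on $\Sigma$, since nothing in our assumptions forbids a collision from leaving a thin wall behind. We also do not treat the generation of the layer from arbitrary data, which for a system may select a slower wave.
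\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
We proceed in three steps.

\emph{First step: the pure phases.} We show that the phase $0$ cannot be invaded faster than $c$, and that the phase $b$ cannot be invaded at all.

\begin{lem}\label{cone}
Let $\delta>0$, $x_0\in\R^n$, $t_0\geq0$, and let $(a,k)$ be either $(0,c(x_0)+\delta)$ or $(b,\delta)$. Suppose that $u^\eps(\cdot,t_0)\to a$ uniformly in $B(x_0,\rho)$. If $a=0$, suppose also that $\rho\leq\rho_0$, where $\rho_0=\rho_0(\delta)>0$ is small and independent of $(x_0,t_0)$. Then $u^\eps\to a$ locally uniformly in the cone
$$\{(x,t):t\geq t_0,\ |x-x_0|+k(t-t_0)<\rho\}.$$
\end{lem}

Let us first deduce from the lemma that
\begin{equation}\label{ahead}
u^\eps\to0\quad\mbox{locally uniformly in }\{S(x)>t\}.
\end{equation}
Fix $\delta$ and put $\Lambda=1+2\delta/c_0$. Decreasing $\rho_0$, we may suppose that $c(x)+\delta\leq\Lambda\inf_{B(x,\rho_0)}c$ for all $x$. Assume that $u^\eps(\cdot,t_0)\to0$ locally uniformly in $\{S>\Lambda t_0\}$, which is true for $t_0=0$. Let $S(x)>\Lambda t$ and $0\leq t-t_0\leq\rho_0/(2c_1+2\delta)$. On the closed ball of center $x$ and radius $(c(x)+\delta)(t-t_0)$ we have $S\geq S(x)-\Lambda(t-t_0)>\Lambda t_0$. The lemma therefore applies in a slightly larger ball, and its cone contains $(x,t)$. The time step is fixed, so by iteration $u^\eps\to0$ locally uniformly in $\{S>\Lambda t\}$. Letting $\delta\to0$ gives (\ref{ahead}).

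\begin{proof}[Proof of Lemma \ref{cone}]
We translate $(x_0,t_0)$ to the origin, fix $0<\iota<\rho/5$, and define $t_1$ by $kt_1=\rho-5\iota$.

1. Let $w$ solve the system with initial datum $a+\chi_0(u(\cdot,0)-a)$, where $\chi_0\in C_c^\infty(B(0,\rho))$ equals one on $B(0,\rho-\iota)$. By (\ref{kato}), $w\to a$ uniformly. Interpolating with the Schauder bounds, $\eps|Dw|+\eps|w_t|\to0$ uniformly.

Take $\chi\in C^\infty_c(B(0,\rho-\iota))$ equal to one on $B(0,\rho-2\iota)$. Take a smooth $\ell>0$ with $|D\ell|\leq1$, $\ell=|x|$ for $|x|\geq\iota$ and $\ell\leq\iota$ elsewhere, and set
$$\varphi=-k(\ell+kt)-\eps(n-1)\log\ell,\qquad\mbox{so that}\qquad H=-k^2(1-|D\ell|^2)+O(\eps).$$
Condition (c) of Lemma \ref{energy} holds for each fixed $\eta$ when $\eps$ is small.

2. If $a=b$, then (a) and (b) follow at once from (\ref{pos}), with $t_*=t_1$.

If $a=0$, let $t_*\leq t_1$ be the largest time such that $|u|\leq\theta$ in $B(0,2\iota)\times[0,t_*]$. In that set $\mathsf e\geq0$, and outside it $H=O(\eps)$, so (b) holds. To check (a), choose $\kappa\leq\min\{1/2,\lambda/4\}$ as in Lemma \ref{oned}(i), depending only on $\delta,c_0,c_1,\lambda$. The quantity
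$$\tfrac12\eps^2|Dz|^2+W(0,z)-\kappa(\eps^2|Dz|^2+|z|^2)$$
is nonnegative in $B(0,2\iota)$. For $|x|\geq\iota$ use polar coordinates and $s=-|x|/\eps$. On each half line the measure $\omega\,dx$ is then a constant multiple of $e^{ks}ds$. Lemma \ref{oned}(i) and Lemma \ref{cut}, with $L=\iota/\eps$, show that the integral of the above quantity against $\omega$ is at least $-o(1)N$. Since $|\mathcal R(x,w,z)-W(0,z)|\leq C(\rho+o(1))|z|^2$, we obtain $E\geq\kappa N/2$ if $\rho_0$ is small. This gives (a), with $C_0$ independent of $\eta$.

3. On the support of $f$ we have $\omega\leq Ce^{-k(\rho-2\iota)/\eps}$, while $\omega\geq C^{-1}e^{-k(\rho-3\iota)/\eps}$ within distance $\eps$ of $\{\ell+kt\leq\rho-3\iota\}$. Apply Lemma \ref{energy} with $C_1\eta t_1<k\iota$. It follows that $Z$ is exponentially small in $\{\ell+kt\leq\rho-3\iota,\ t\leq t_*\}$. This set contains $B(0,2\iota)\times[0,t_*]$, hence $t_*=t_1$ for small $\eps$. As $\iota\to0$ these sets exhaust the cone.
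\end{proof}

\emph{Second step: propagation along a ray.} Fix $x_0\notin\Sigma$ with $r_0=S(x_0)\geq0$. We use the coordinates $(r,y)$ and the radius $\rho$ of Section \ref{prel}, and we put
$$t_1=r_0+\rho,\qquad\mathcal O'=[-2\rho,r_0+2\rho]\times\{|y|\leq3\rho\},\qquad p=r-t.$$
Formula (\ref{profile}) is an immediate consequence of the next two lemmas. The first provides a solution with a smooth layer, and we prove it in Section \ref{smooth}. The second is the locality principle.

\begin{lem}\label{local}
There are $\delta_0>0$, a smooth function $\sigma(t,y)$ and, for small $\eps$, a solution $w$ of the system in $X(\mathcal O')\times[0,t_1]$, such that $w(\cdot,0)=g^\eps$ for $|r|\leq\delta_0$ and
$$|w-U|+\eps|D(w-U)|+\eps|(w-U)_t|\leq C\eps,\qquad U=q\big(c(x)(p/\eps+\sigma),x\big).$$
\end{lem}

\begin{lem}\label{locality}
There is $\delta'>0$ such that, for small $\eps$, $|u^\eps-w|\leq e^{-\delta'/\eps}$ whenever $|p|\leq\delta'$, $|y|\leq\rho$ and $0\leq t\leq t_1$.
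\end{lem}

\begin{proof}[Proof of Lemma \ref{locality}]
We apply Lemma \ref{energy} in $Q=\{|p|\leq\delta,\ |y|\leq2\rho,\ 0\leq t\leq t_1\}$, for a small $\delta\leq\min\{\delta_0,\rho/2\}$. The function $\chi$ is supported in $Q$ and equals one for $|p|\leq\delta/2$, $|y|\leq3\rho/2$. In particular $z(\cdot,0)=0$.

1. We first choose the weight. Let
$$\varphi=c(x)^2h(p)-\psi(y,t),\qquad h(p)=p-\tfrac K2p|p|,\qquad\psi=\nu(1+t)(|y|-\rho)_+^2.$$
Fix $\nu>0$ so small that $\psi_t\geq|D\psi|^2$. If $2K\delta\leq1$, then $\frac12\leq h'=1-K|p|\leq1$ in $Q$, and (\ref{lap}) gives
$$H=-c^2h'(1-h')-\psi_t+|D\psi|^2+O(|p|).$$
The last term is bounded independently of $K$, whereas $c^2h'(1-h')\geq c_0^2K|p|/2$. We fix $K$ so large that
\begin{equation}\label{H}
H\leq0\quad\mbox{in }Q.
\end{equation}
Since $D\varphi\cdot DS=1+O(|p|)$ and $q_s$ decays exponentially, Lemma \ref{local} yields
\begin{equation}\label{cc}
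\eps|w_t+D\varphi\cdot Dw|\leq C|p|\,|q_s|+C\eps\leq C\eps.
\end{equation}

2. Next we estimate $f$. We claim that, if $\delta$ is small, then for each $\beta>0$ and all small $\eps$
\begin{equation}\label{decay}
|Z|+\eps|DZ|\leq Ce^{-c(x)^2(p-\beta)_+/\eps}\quad\mbox{in }Q.
\end{equation}
Let $(x',t')$ be a point of $Q$, or close to $Q$, at which $p>\beta$. Consider the region
$$\{|x-x'|<\rho_1,\ (t'-\rho_1)_+<t\leq t',\ p>\beta\}.$$
For $\rho_1$ and $\delta$ small it lies in the domain of $w$, and $Z=0$ on its part at time $t=0$. By (\ref{ahead}) both $u$ and $w$ tend to $0$ uniformly there, so (\ref{kato}) holds and $|Z|\leq1$. The function
$$\exp\Big(-\frac{c(x')^2(p-\beta)}\eps\Big)+\exp\Big(\frac{|x-x'|^2+\rho_1(t'-t)-\rho_1^2}\eps\Big)$$
dominates $|Z|$ on the parabolic boundary. The operator $\eps\partial_t-\eps^2\Delta$ multiplies each of the two terms by a factor $O(\rho_1+\eps)$. Hence this function is a supersolution of (\ref{kato}) for a small $\rho_1$, independent of $\beta$ and $\delta$. We now fix $\delta$ with $c_1^2\delta\leq\rho_1^2$, and evaluate at $(x',t')$ to get the bound on $Z$. The bound on $DZ$ follows from local estimates at scale $\eps$ for the linear system solved by $Z$. This proves (\ref{decay}).

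On the support of $f$ we have $p\leq-\delta/2$, or $p\geq\delta/2$, or $|y|\geq3\rho/2$. In these three cases $\varphi-2c^2(p-\beta)_+$ is at most, respectively,
$$-c_0^2\delta/4,\qquad-c_0^2\delta/2+2c_1^2\beta,\qquad-\nu\rho^2/4+c_1^2\beta.$$
Taking $\beta$ small we find $M>0$ such that
\begin{equation}\label{source}
\int\omega|f|^2dx\leq Ce^{-3M/\eps}\quad\mbox{for }0\leq t\leq t_1.
\end{equation}

3. We now use the minimality of the wave. We claim that for every Lipschitz function $\vartheta\geq0$ on $Q$ and every small $\beta>0$,
\begin{equation}\label{almost}
\int\vartheta\,\omega\,\mathsf e\,dx\geq-C(\beta+o(1))N,
\end{equation}
where $C$ depends on $\vartheta$ but not on $\beta$.

For $p\leq-\beta$ we have $w\to b$, and for $p\geq\beta$ both $w$ and $w+z$ tend to $0$. Thus $\mathsf e\geq0$ for $|p|\geq\beta$ by (\ref{pos}), and it is enough to integrate over $|p|\leq2\beta$. We do so on each ray. Fix $(y,t)$, put $\bar x=X(t,y)$ and $\bar c=c(\bar x)$, and replace $r$ by the variable
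$$s=\frac{c(x)^2h(p)}{\eps\bar c}.$$
Then $\omega=e^{-\psi/\eps}e^{\bar cs}$ exactly, and $\psi$ is constant on the ray. Moreover
$$\eps\frac{ds}{dr}=\bar c+O(\beta),\qquad\eps^2|Dz|^2\geq(1-C\beta)|z_s|^2,\qquad w=q(s+\bar c\sigma,\bar x)+o(1).$$
The last formula holds because $s=(\bar cp/\eps)(1+O(|p|))$ and the derivatives of $q$ decay exponentially. Also $\vartheta$ and the Jacobian of $X$ differ by $O(\beta)$ from their values at $\bar x$. Therefore, up to an error bounded by $C(\beta+o(1))$ times the contribution of the ray to $N$, its contribution to the left hand side of (\ref{almost}) is at least a nonnegative multiple of
$$\int e^{\bar cs}\Big(\frac12|z_s|^2+\mathcal R\big(\bar x,q(s+\bar c\sigma,\bar x),z\big)\Big)ds.$$
Again by (\ref{pos}), this integrand is nonnegative on the two end intervals $\beta\leq|p|\leq2\beta$, whose length in $s$ is at least $\beta/(C\eps)$. Lemma \ref{oned}(ii) and Lemma \ref{cut} bound the integral from below by $-o(1)\int e^{\bar cs}(|z_s|^2+|z|^2)ds$. Integration in $y$ gives (\ref{almost}).

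4. Taking $\vartheta=1$ and then $\vartheta=-H$, which is allowed by (\ref{H}), and recalling that $\beta$ is arbitrary, we get
$$E\geq-o(1)N,\qquad\int\omega H\mathsf e\,dx\leq o(1)N,$$
uniformly in $t$. Fix $\eta\in(0,1]$. The second inequality and (\ref{H}) give (b) for small $\eps$, and (\ref{cc}) gives (c). By the first inequality,
$$N\leq2E+CI\leq\Big(2+\frac C\eta\Big)(E+\eta I)+\frac{o(1)}\eta N.$$
Thus (a) holds for small $\eps$, with $C_0$ independent of $\eta$. We choose $\eta$ with $C_1\eta t_1\leq M$. Lemma \ref{energy} and (\ref{source}) yield $N\leq e^{-M/\eps}$ on $[0,t_1]$. Finally, if $|y|\leq\rho$ and $|p|$ is small, then $\chi=1$ and $\varphi\geq-M/2$, so $Z$ is exponentially small there.
\end{proof}

\emph{Third step: conclusion.} The convergence in $\{v>0\}$ is (\ref{ahead}). Let $x_0\notin\Sigma$ and $S(x_0)<t$. We look for $t_0\leq t$ such that $u^\eps(\cdot,t_0)\to b$ uniformly in a ball around $x_0$. If $x_0\in\Omega$ we take $t_0=0$. Otherwise, by (\ref{profile}), any $t_0\in(S(x_0),t)$ close enough to $S(x_0)$ will do. We apply Lemma \ref{cone} with $a=b$ and with $\delta$ so small that the cone contains $(x_0,t)$. It gives $u^\eps\to b$ uniformly near $(x_0,t)$. The convergence in $L^1_{\rm loc}$ follows because $u^\eps$ is bounded and $\Sigma\cup\{S=t\}$ has measure zero.
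\end{proof}

\section{The smooth layer}\label{smooth}

It remains to prove Lemma \ref{local}. This is where we use (\ref{nd}).

To avoid boundary conditions we extend the problem to all $(r,y)\in\R^n$. Let $\pi:\R^n\to\mathcal O$ be smooth, equal to the identity near $\mathcal O'$ and constant outside a compact set. In this section $X$, $c$ and the coefficients in (\ref{lap}) are composed with $\pi$, and $\mathcal A$ denotes the resulting uniformly elliptic operator. We solve
\begin{equation}\label{model}
\eps w_t-\eps^2\mathcal Aw+W_u(X,w)=0\quad\mbox{in }\R^n\times(0,t_1],
\end{equation}
which is the original system on $\mathcal O'$. Let $P(\xi,r,y)=q(c\xi,X)$, so that
\begin{equation}\label{P}
c^{-2}P_{\xi\xi}+P_\xi=W_u(X,P).
\end{equation}
At $r=t$ we define
$$\Theta(\xi,t,y)=P_\xi(\xi,t,y),\qquad\Theta^*=\frac{e^{c^2\xi}\,\Theta}{\int e^{c^2\xi}|\Theta|^2d\xi},\qquad\Pi z=\int z\cdot\Theta^*d\xi.$$
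By (\ref{tw}), $\Theta$, $\Theta^*$ and their derivatives decay exponentially as $|\xi|\to\infty$. The shift is defined by
\begin{equation}\label{sigma}
\sigma_t=\gamma^0+2c^{-2}\,\Pi P_{\xi r}\quad\mbox{at }r=t,\qquad\sigma(0,y)=0.
\end{equation}

We work in the variables
$$\xi=\frac{r-t}\eps+\sigma(t,y),\qquad Y=\frac y\eps,\qquad\tau=\frac t\eps.$$
We denote by $\|\cdot\|_0$, $\|\cdot\|_\alpha$, $\|\cdot\|_{2+\alpha}$ the supremum norm and the parabolic H\"older norms in these variables on $\{0\leq\tau\leq\tau_1\}$, where $\tau_1\leq t_1/\eps$. The residual of $U=P(\xi,r,y)$ in (\ref{model}) is
$$\mathcal E=\eps\big[(\sigma_t-\gamma^0)P_\xi-2c^{-2}P_{\xi r}\big]+O(\eps^2).$$
Since $r-t=\eps(\xi-\sigma)$, the choice (\ref{sigma}) gives
\begin{equation}\label{res}
\|\mathcal E\|_\alpha\leq C\eps,\qquad\|\Pi\mathcal E\|_0\leq C\eps^2.
\end{equation}

The linearized operator $\mathcal L=\eps\partial_t-\eps^2\mathcal A+W_{uu}(X,U)$ is uniformly parabolic in the new variables, with scalar principal part and bounded smooth coefficients. Up to terms whose coefficients are $O(\eps(1+|\xi|))$ together with their first derivatives, it equals $\mathcal H+\mathcal L_0$, where
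$$\mathcal H=\partial_\tau-\gamma^{ij}\partial_{Y_i}\partial_{Y_j},\qquad\mathcal L_0=-c^{-2}\partial_\xi^2-\partial_\xi+W_{uu}(X,P),$$
both evaluated at $r=t$. We have $\mathcal L_0\Theta=0$ and $\Pi\mathcal L_0=0$, and the derivatives of $\Theta,\Theta^*$ in $(Y,\tau)$ carry a factor $\eps$. Hence, for $z=z(\xi,Y,\tau)$ and $\zeta=\zeta(Y,\tau)$,
\begin{equation}\label{comm}
\|\Pi\mathcal Lz-\mathcal H\Pi z\|_\alpha\leq C\eps\|z\|_{2+\alpha},\qquad
\|\mathcal L(\zeta\Theta)-(\mathcal H\zeta)\Theta\|_\alpha\leq C\eps\|\zeta\|_{2+\alpha}.
\end{equation}

\begin{lem}\label{linear}
There is $C$, independent of $\tau_1$ and of small $\eps$, such that every $z\in C^{2+\alpha}$ with $\Pi z\equiv0$ satisfies
$$\|z\|_{2+\alpha}\leq C\big(\|\mathcal Lz\|_\alpha+\|z(\cdot,0)\|_{2+\alpha}\big).$$
\end{lem}
\begin{proof}
The Schauder estimates give this inequality with $\|z\|_0$ added on the right. If the lemma fails, there are therefore $\eps_j\to0$ and $z_j$, bounded in $C^{2+\alpha}$, with $\Pi z_j=0$, $\|z_j\|_0=1$ and $\|\mathcal Lz_j\|_\alpha+\|z_j(\cdot,0)\|_{2+\alpha}\to0$. Choose points with $|z_j(\xi_j,Y_j,\tau_j)|\geq1/2$. The maximum principle gives $|z_j|\leq o(1)e^{C\tau}$, so $\tau_j\to+\infty$. We translate $(Y_j,\tau_j)$ to the origin, and also $\xi_j$ if it is unbounded. Along a subsequence we obtain a bounded nonzero solution $z$, defined for all $\tau\leq0$, of a system whose coefficients do not depend on $(Y,\tau)$.

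If $|\xi_j|\to\infty$, the zero order coefficient of this system is the Hessian of $W$ at a well. Then $|z|$ is a bounded ancient subsolution of a scalar equation with damping $\lambda$, and so $z=0$.

If $\xi_j$ is bounded, then $(\mathcal H+\mathcal L_0)z=0$ with frozen $(t,y)$, and $\Pi z=0$. Take $\xi_0$ such that $|P|\leq\theta$ for $\xi\geq\xi_0$. In $\{\xi\geq\xi_0,\ \tau\geq\tau'\}$ we compare $|z|$ with $e^{-c^2(\xi-\xi_0)}+e^{-\lambda(\tau-\tau')/2}$, and let $\tau'\to-\infty$. This shows that $z$, and hence its derivatives, are $O(e^{-c^2\xi})$ as $\xi\to+\infty$. Consequently $J(Y,\tau)=\int e^{c^2\xi}|z|^2d\xi$ is bounded. By the last part of Lemma \ref{oned}, for some $\lambda_0>0$,
$$\mathcal HJ\leq-2\int e^{c^2\xi}z\cdot\mathcal L_0z\,d\xi\leq-\lambda_0J.$$
Since $J$ is bounded and ancient, $J=0$. In both cases we have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
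1. Choose $\delta_0$ and a cut-off function $\chi_1$ equal to one on $\{|r|\leq\delta_0,\ |y|\leq3\rho\}$, supported where $\pi$ is the identity and the last line of (\ref{data}) holds. Let $w$ solve (\ref{model}) with $w=U+\chi_1(g^\eps-U)$ at $t=0$. Like $u^\eps$, it exists up to time $t_1$ and is bounded in $C^{2+\alpha}$. Set $z=w-U$. Since $d-cS=O(d^2)$ near $\partial\Omega$, assumptions (\ref{tw}) and (\ref{data}) give $\|z(\cdot,0)\|_{2+\alpha}\leq C\eps$. Moreover
$$\mathcal Lz=-\mathcal E-\mathcal N,\qquad\mathcal N=W_u(X,U+z)-W_u(X,U)-W_{uu}(X,U)z.$$
The term $\mathcal N$ is the product of $z$ and a matrix bounded in $C^\alpha$, so the Schauder estimates give
\begin{equation}\label{sch}
\|z\|_{2+\alpha}\leq C(\|z\|_0+\eps).
\end{equation}

2. Let $\tau_1\leq t_1/\eps$ be any time such that $\|z\|_0\leq\sqrt\eps$. Then $\|\mathcal N\|_\alpha\leq C\eps$, and thus $\|\mathcal Lz\|_\alpha\leq C\eps$. Write
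$$z=\zeta\Theta+z^\perp,\qquad\zeta=\Pi z,\qquad\Pi z^\perp=0.$$
The two inequalities in (\ref{comm}) give in turn $\|\mathcal H\zeta\|_\alpha\leq C\eps$ and $\|\mathcal Lz^\perp\|_\alpha\leq C\eps$. By Lemma \ref{linear} and (\ref{sch}),
\begin{equation}\label{perp}
\|z^\perp\|_{2+\alpha}\leq C\eps,\qquad\|z\|_{2+\alpha}\leq C(\|\zeta\|_0+\eps).
\end{equation}

3. To control $\zeta$ for times of order $1/\eps$ we need a cancellation. Differentiating (\ref{P}) twice in $\xi$, we find at $r=t$ that $W_{uuu}(X,P)(\Theta,\Theta)=-\mathcal L_0P_{\xi\xi}$, and this is annihilated by $\Pi$. Since $|z|\leq\sqrt\eps$ and $|z^\perp|\leq C\eps$, Taylor's formula gives
$$\mathcal N=\tfrac12\zeta^2\,W_{uuu}(X,P)\big|_{r=t}(\Theta,\Theta)+O(\eps\|z\|_0).$$
Hence $|\Pi\mathcal N|\leq C\eps\|z\|_0$. Together with (\ref{res}), (\ref{comm}) and (\ref{perp}) this yields
$$\|\mathcal H\zeta\|_0\leq C\eps(\|\zeta\|_0+\eps),$$
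and the same holds on every shorter time interval starting at $0$. The maximum principle for the scalar operator $\mathcal H$ and Gronwall's lemma give $\|\zeta\|_0\leq C\eps e^{C\eps\tau_1}\leq C\eps$.

By (\ref{perp}) we conclude that $\|z\|_{2+\alpha}\leq C\eps$, with $C$ independent of $\tau_1$. For small $\eps$ this improves the bound $\|z\|_0\leq\sqrt\eps$, so by continuity we can take $\tau_1=t_1/\eps$. The restriction of $w$ to $\mathcal O'$ has the required properties.
\end{proof}

\end{document}
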